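\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Hb}{\overline H}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Smoothness of the effective Hamiltonian]{Smoothness of the effective Hamiltonian for the randomly forced inviscid Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

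\begin{abstract}
The effective Hamiltonian $\Hb(b)$ of the inviscid Burgers equation on a torus, with mean velocity $b$ and a force which is white in time, is known to be $C^1$. Bec and Khanin raised the problem of its higher smoothness. We prove that $\Hb$ is $C^\infty$, in any dimension, for a generic finite family of forcing potentials and for every nondegenerate forcing by Fourier modes. More generally, the stationary solution has response of all orders. Whenever the potentials embed the torus, $\Hb$ is locally uniformly convex, so that phase locking never occurs.
\end{abstract}
\maketitle

\section{Introduction}

The effective Hamiltonian of a Hamilton--Jacobi equation on $\T^d=\R^d/2\pi\Z^d$ is the number $\Hb$ for which solutions behave like $-t\Hb$ at large times. We study it for
\begin{equation}\label{HJ}
\partial_t\psi+\tfrac12|b+\nabla\psi|^2+V(x)+\sum_{i=1}^M F_i(x)\,\dot W^i_t=0\, ,
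\end{equation}
where $b\in\R^d$, the functions $V$ and $F_i$ are smooth, and the $W^i$ are independent Brownian motions. The field $b+\nabla\psi$ solves the randomly forced inviscid Burgers equation with mean velocity $b$. The function $b\mapsto\Hb(b)$ is convex. It is the random version of Mather's $\alpha$-function, and its gradient is the rotation vector of the minimising orbits.

For deterministic forces the dependence on $b$ is irregular. In the time-periodic case with $d=1$, the rotation number typically locks at every rational value \cite{Ma}, so that $\Hb$ has infinitely many flat pieces.

The random theory was founded by E, Khanin, Mazel and Sinai \cite{EKMS} for $d=1$, and by Iturriaga and Khanin \cite{IK} for all $d$. Its standard nondegeneracy hypothesis is that $F=(F_1,\dots,F_M)$ embeds $\T^d$ in $\R^M$. The stationary solution and the global minimiser are then unique, and $\Hb$ is $C^1$ (see Gomes, Iturriaga, Khanin and Padilla \cite{GIKP}). If $V=0$ and the noise is homogeneous in space, Galilean invariance gives $\Hb(b)=\Hb(0)+|b|^2/2$. Otherwise no formula is available. In their survey, Bec and Khanin \cite[\S6.2]{BK} expect that randomness makes $\Hb$ strictly convex, as had been checked for $d=1$, and they leave its higher smoothness as an open problem.

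Related results concern either viscous equations or the first derivative. Hairer and Majda \cite{HMj} proved linear response for a class of dissipative stochastic equations, and Dunlap and Gu \cite{DG} differentiated the stationary solution of the viscous Burgers equation with respect to $b$. On $\R^d$, effective Lagrangians were shown to be differentiable by Bakhtin and Dow \cite{BD}, see also \cite{BE}. In \eqref{HJ} there is no viscosity, and the solution is a minimum over curves. For fixed noise it is only Lipschitz in $b$. Any further smoothness has to come from averaging over a noise which has finitely many components.

\smallskip
Our main result (Theorem~\ref{main}) answers the question of Bec and Khanin for generic forcing and for Fourier forcing. The picture, for an embedding $F$, an arbitrary smooth $V$ and any $d$, is as follows.

\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{enumerate}
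\item If $F$ satisfies one of two bracket conditions, (B1) or (B2), then $\Hb$ is $C^\infty$ (Theorem~\ref{main}).
\item Condition (B1) holds if $d$ linearly independent wave vectors are forced. Condition (B2) holds for generic $F$ if $M\ge 2d+1$ (Proposition~\ref{examples}).
\item Under (B1), the stationary average of every Lipschitz observable is $C^\infty$ in $b$. Under (B2), the effective Hamiltonian and all $n$-point functions of the stationary solution are $C^\infty$ in $(b,V)$ (Theorem~\ref{main}).
\item With no bracket condition, the Hessian of $\Hb$ is locally bounded below by a positive constant (Theorem~\ref{curv}).
\item Under (B1) or (B2), the map from $b$ to the rotation vector is a $C^\infty$ diffeomorphism of $\R^d$ (Corollary~\ref{diffeo}).
\end{enumerate}
We do not know whether (i) holds for the embeddings which satisfy neither condition, and we do not treat kicked forces.

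\smallskip
To prove (i) and (iii), we compensate a change of the parameter by a shift of the noise. Such shifts are classical in Malliavin calculus (see \cite{HM}). Here, because of the shocks, a single shift must work for all competing minimisers at once. We construct shifts of size about $\rho^{-1}$ which do so up to an error $\rho^J$, with $J$ arbitrary. Repeated integration by parts then gives Taylor expansions, although the solution itself is never differentiated more than once. A similar balance between an approximation error and an integration by parts is used for densities in \cite{FP}, \cite{BC}. For generic $F$ we need one more fact: with very high probability, the competing minimisers form a bounded number of small clusters. The proof of (iv) uses instead the joint concavity of the minimal action in $b$ and the noise.

Section~\ref{setting} contains the setting and the bracket conditions. In Section~\ref{memory} we show that the initial condition is forgotten faster than any power of time, uniformly in the parameters. The shifts are built in Section~\ref{shifts}, and the main theorem is stated and proved in Section~\ref{proofmain}. Section~\ref{curvature} deals with convexity. Two facts about convex functions are proved in the appendix.

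\section{The setting, the minimisers and the bracket conditions}\label{setting}

\subsection{Actions and minimisers}

Let $W$ be a two-sided standard Brownian motion in $\R^M$. Except in Proposition~\ref{examples}, the map $F:\T^d\to\R^M$ is a fixed $C^\infty$ embedding. The parameter $\theta=(b,V)$ ranges over a closed ball $\Theta$ in a finite-dimensional affine subspace of $\R^d\times C^\infty(\T^d)$. Constants $C,c>0$ may change from line to line, and they are uniform in $\theta\in\Theta$. We write $R_t$ for any random variable of the form
\[
C\Bigl(1+\sup_{|r-t|\le2}|W_r-W_t|\Bigr)^C .
\]
An event depending on a small parameter $\epsilon$ is \emph{negligible} if its probability is $O(\epsilon^n)$ for every $n$.

The action of an $H^1$ curve $\gamma:[s,t]\to\T^d$ is
\[
\cA_{s,t}(\gamma)=\int_s^t\Bigl(\tfrac12|\dot\gamma|^2-b\cdot\dot\gamma-V(\gamma)\Bigr)dr-\int_s^tF(\gamma)\cdot dW .
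\]
The last integral is defined for every continuous path $W$ by
\begin{equation}\label{parts}
\int_s^tF(\gamma)\cdot dW=\bigl[w\cdot F(\gamma)\bigr]_s^t-\int_s^t\nabla(w\cdot F)(\gamma)\cdot\dot\gamma\,dr\, ,
\end{equation}
where $w$ is $W$ minus any constant. Let $A_{s,t}(x,y)$ be the least action of a curve from $x$ to $y$. A curve attaining it is a \emph{minimiser}. The viscosity solution of \eqref{HJ} is given by the Lax--Oleinik operators
\[
K_{s,t}\varphi(y)=\min_x\bigl(\varphi(x)+A_{s,t}(x,y)\bigr)\, ,\qquad\varphi\in C(\T^d)\, .
\]
A curve realising $K_{s,t}\varphi(y)$ for some $y$ is a \emph{$\varphi$-minimiser}. The operators $K_{s,t}$ increase neither the sup norm nor the oscillation $\osc=\max-\min$ of a difference of two functions. Reversing time gives a problem of the same type, with $-b$ in place of $b$.

The following bounds are standard (see \cite{IK}). They hold for every continuous path $W$, and only its increments in $[s,t]$ matter.

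\begin{lemma}\label{basic}
Let $\gamma$ be a minimiser from $x$ to $y$ on $[s,t]$, with $t-s\ge1$. Then $\gamma$ is $C^1$, we have $|\dot\gamma_r|\le R_r$, and the pair $q=\gamma$, $P=\dot\gamma+\nabla(w\cdot F)(\gamma)$ solves
\begin{equation}\label{ham}
\dot q=P-\nabla(w\cdot F)\, ,\qquad \dot P=\nabla^2(w\cdot F)\bigl(P-\nabla(w\cdot F)\bigr)-\nabla V .
\end{equation}
The function $A_{s,t}$ is $R_s$-Lipschitz in $x$ and $R_t$-Lipschitz in $y$, and
\begin{equation}\label{semic}
\begin{aligned}
A_{s,t}(x,y+h)&\le A_{s,t}(x,y)+(\dot\gamma_t-b)\cdot h+R_t|h|^2 ,\\
A_{s,t}(x+h,y)&\le A_{s,t}(x,y)-(\dot\gamma_s-b)\cdot h+R_s|h|^2 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{parts}, the action is, up to boundary terms, the integral of a Lagrangian which is continuous in time and smooth in $(\gamma,\dot\gamma)$. Its Euler--Lagrange equation is \eqref{ham}. Take $w=W-W_r$ and a unit subinterval containing $r$. Comparison with a geodesic bounds the $L^2$ norm of $\dot\gamma$ there by $R_r$. By \eqref{ham} we get the same bound for $P$ and $\dot P$, hence $|\dot\gamma_r|\le R_r$. Replacing $\gamma_r$ by $\gamma_r+(r-t+1)_+h$ gives the first line of \eqref{semic} for $|h|\le1$. This implies the Lipschitz bound in $y$, and then the case $|h|>1$. The variable $x$ is symmetric.
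\end{proof}

In particular $A_{s,t}$ is locally Lipschitz in $\theta$ and in $W$ (for the sup norm), with constants growing polynomially in $W$. When $(\theta,W)$ converges, the corresponding minimisers have uniformly convergent subsequences, whose limits are minimisers. The same is true of $\varphi$-minimisers.

\subsection{Two bracket conditions}

Let $\cU$ be the linear span of the functions
\[
(\nabla F_{i_1}\cdot\nabla)\cdots(\nabla F_{i_n}\cdot\nabla)F_l\, ,\qquad n\ge0\, .
\]
Let $\cV$ be the linear span of the vector fields $\nabla f$, for $f\in\cU$, and of the Lie brackets $[\nabla F_i,\nabla F_l]=\nabla^2F_l\,\nabla F_i-\nabla^2F_i\,\nabla F_l$. Finally, let $\cG$ be the space of functions $g(q,p)=f(q)+p\cdot v(q)$ on $\T^d\times\R^d$, with $f\in\cU$ and $v\in\cV$.

\begin{definition}
The forcing $F$ satisfies (B1) if $\cV$ contains the constant vector fields. It satisfies (B2) if no nonzero distribution with finite support in $\T^d$ vanishes on $\cU$.
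\end{definition}

Neither condition involves $V$ or the overall amplitude of the noise. The second one resembles the conditions used to control ensembles of points \cite{AS}.

\begin{proposition}\label{examples}
{\rm(a)} If the span of the $F_i$ contains $\cos n\cdot x$ and $\sin n\cdot x$ for $d$ linearly independent vectors $n\in\Z^d$, then {\rm(B1)} holds.

{\rm(b)} If $M\ge2d+1$, the embeddings which satisfy {\rm(B2)} form a residual subset of $C^\infty(\T^d,\R^M)$.
\end{proposition}

Part (a) covers every embedding whose span is generated by pairs $\cos n\cdot x$, $\sin n\cdot x$, with arbitrary amplitudes and correlations. Any further smooth potentials may be added.

\begin{proof}
Part (a) follows from $[\nabla\cos n\cdot x,\nabla\sin n\cdot x]=|n|^2n$.

For (b), embeddings are open and dense by Whitney's theorem. Nonzero distributions of bounded order, carried by a given number of distinct points, are parametrised by a finite-dimensional manifold $\mathcal N$. If $\mathcal C\subset\mathcal N$ is compact, the set of those $F$ for which no $\mu\in\mathcal C$ vanishes on $\cU$ is open. It suffices to show that it is dense. After a small perturbation, $\nabla F_1,\dots,\nabla F_{M-1}$ have no common zero. We fix these $M-1$ functions and vary $F_M$.

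Let $\mu\in\mathcal C$. At a point where the order of $\mu$ is attained, some $\nabla F_i$ with $i<M$ does not vanish. The order of $f\mapsto\mu(\nabla F_i\cdot\nabla f)$ is then larger by one. Put $N=\dim\mathcal N+1$. Iterating, we find products $L_1,\dots,L_N$ of the operators $\nabla F_i\cdot\nabla$, $i<M$, such that the $\mu\circ L_j$ are linearly independent. Choose smooth $f_l$ with $\mu(L_jf_l)=\delta_{jl}$. The matrix $\mu'(L_jf_l)$ stays invertible for $\mu'$ in a compact neighbourhood $O$ of $\mu$. So, for any $F_M$, the equations
\[
\mu'\Bigl(L_j\bigl(F_M+\textstyle\sum_lt_lf_l\bigr)\Bigr)=0\, ,\qquad1\le j\le N,
\]
determine $t\in\R^N$ as a smooth function of $\mu'\in O$. The image of this function has measure zero. Hence, for an open and dense set of $F_M$, no $\mu'\in O$ vanishes on $\cU$. Finitely many such $O$ cover $\mathcal C$.
\end{proof}

\section{Lax--Oleinik operators and their loss of memory}\label{memory}

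\subsection{The estimate and its consequences}

Put
\begin{align*}
\Delta_{s,t}&=\sup_{\varphi,\varphi'}\osc(K_{s,t}\varphi-K_{s,t}\varphi')\\
&=\sup_{x,x',y,y'}\bigl(A_{s,t}(x,y')+A_{s,t}(x',y)-A_{s,t}(x,y)-A_{s,t}(x',y')\bigr)\, .
\end{align*}
This quantity cannot increase when $[s,t]$ is enlarged, and $\Delta_{s,s+1}\le R_s$.

\begin{proposition}\label{mix}
For $T\ge1$ we have $\E\,\Delta_{0,T}^2\le Ce^{-cT^{1/3}}$.
\end{proposition}

Exponential convergence is known for $d=1$ \cite{Bor}, and almost surely for kicked forces \cite{IKZ}. We need white noise in any dimension, with uniformity in $\theta$, so we give a proof. The function $Q_t$ below, and the idea of deducing its nondegeneracy from convexity in the noise, come from Khanin and Zhang \cite{KZ}.

Write $S_T=K_{0,T}0$. The proposition implies that the stationary solution
\[
\psi_t=\psi_t^\theta=\lim_{s\to-\infty}\bigl(K_{s,t}\varphi-K_{s,t}\varphi(0)\bigr)
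\]
exists almost surely and does not depend on $\varphi$. For integer $T$ we have $K_{0,T}\psi_0(0)=\sum_{n<T}K_{n,n+1}\psi_n(0)$. By the ergodic theorem, $-S_T/T$ converges, almost surely and in $L^1$, to the constant $\Hb(\theta)=-\E\,K_{0,1}\psi_0(0)$. Moreover,
\begin{equation}\label{finite}
\begin{gathered}
\|S_T-S_T(0)-\psi_T\|_\infty\le\Delta_{0,T}\, ,\\
\bigl|\Hb+\E\,S_{T+1}(0)-\E\,S_T(0)\bigr|\le\E\,\Delta_{0,T}\, .
\end{gathered}
\end{equation}

\subsection{Pinning and nondegeneracy}

Suppose that all $\varphi$-minimisers and all $\varphi'$-minimisers on $[0,T]$ lie, at some time $t$, in a set $\Sigma$. If $A_{t,T}$ is $B$-Lipschitz in its first variable and $z\in\Sigma$, then both $K_{0,T}\varphi$ and $K_{0,T}\varphi'$ are within $B\operatorname{diam}\Sigma$ of $A_{t,T}(z,\cdot)$ plus a constant. Thus
\begin{equation}\label{bottleneck}
\osc(K_{0,T}\varphi-K_{0,T}\varphi')\le4B\operatorname{diam}\Sigma\, .
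\end{equation}
Fix a point $x_0$ at which $|F|$ is maximal.

\begin{lemma}\label{pin}
There is $C_0$ with the following property. For all $B,\epsilon>0$ there is an event of positive probability, determined by the increments of $W$ in $[0,1]$, on which, for all $\theta\in\Theta$:

{\rm(a)} every minimiser on $[0,1]$ has length at most $C_0$;

{\rm(b)} for every $x$ and every $B$-Lipschitz function $g$, the minimum points of $A_{0,1}(x,\cdot)+g$ are within $\epsilon$ of $x_0$.
\end{lemma}

\begin{proof}
Since $F$ is injective, $f=F(x_0)\cdot F$ has its only maximum at $x_0$. For large $\lambda$, consider the paths $w=W-W_0$ with $\|w\|_\infty<\lambda|F(x_0)|+1$ and
\[
|w_1-\lambda F(x_0)|+\|w\|_{L^1}<\epsilon' .
\]
They form a nonempty open set, on which the velocities of minimisers are bounded in terms of $\lambda$. Let $\cA^0$ and $A^0$ be the action and the least action on $[0,1]$ without noise. If $\epsilon'$ is small, \eqref{parts} gives $|\cA_{0,1}(\gamma)-\cA^0(\gamma)+\lambda f(\gamma_1)|\le1$ for the minimisers of both problems. So minimisers have bounded $\cA^0$, which gives (a). Also $|A_{0,1}(x,y)-A^0(x,y)+\lambda f(y)|\le1$, which gives (b) if $\lambda$ is large.
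\end{proof}

Choose $B$ so that $A_{1,2}$ is $B$-Lipschitz with probability at least $1/2$. Independence, Lemma~\ref{pin} and \eqref{bottleneck} show that $\inf_\theta\PP(\Delta_{0,2}\le\epsilon)>0$ for each $\epsilon>0$. Using disjoint intervals, we get
\begin{equation}\label{soft}
\lim_{T\to\infty}\ \sup_{\theta\in\Theta}\PP(\Delta_{0,T}>\epsilon)=0\, .
\end{equation}

Now fix $T\ge2$ and a deterministic $\varphi$. Let $m$ be the minimum of $\varphi(\gamma_0)+\cA_{0,T}(\gamma)$ over all curves, and let $\gamma$ attain it. The \emph{excess} of a curve $\sigma$ is $\varphi(\sigma_0)+\cA_{0,T}(\sigma)-m$. The least excess of a curve with $\sigma_t=x$ is
\[
Q_t(x)=\psi^-_t(x)+\psi^+_t(x)-m\, ,\qquad\psi_t^-=K_{0,t}\varphi\, ,\quad\psi^+_t=\min_yA_{t,T}(\cdot,y)\, .
\]
Let $\kappa_t$ be the largest $\kappa\ge0$ such that $Q_t(x)\ge\kappa\dist(x,\gamma_t)^2$ for all $x$. It does not depend on the choice of $\gamma$.

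\begin{lemma}\label{nondeg}
Let $1\le t\le T-1$.

{\rm(a)} If $v$ is the velocity at time $t$ of a curve realising $\psi_t^-(x)$ or $\psi_t^+(x)$, then $|v-\dot\gamma_t|\le R_t\dist(x,\gamma_t)$.

{\rm(b)} We have $\PP(\kappa_t<\kappa)\le C\sqrt\kappa$, with $C$ independent of $\varphi$, $t$ and $T$.
\end{lemma}

\begin{proof}
Let $\delta=\dist(x,\gamma_t)$, and take lifts with $|x-\gamma_t|=\delta$. Put
\[
f^\pm(y)=\psi_t^\pm(y)-\psi_t^\pm(\gamma_t)\pm(\dot\gamma_t-b)\cdot(y-\gamma_t)\, .
\]
By \eqref{semic}, both functions are at most $R_t|y-\gamma_t|^2$. Their sum is $Q_t\ge0$, so $|f^\pm(y)|\le R_t|y-\gamma_t|^2$. For the relevant sign, \eqref{semic} also gives $f^\pm(x+h)\le f^\pm(x)\mp(v-\dot\gamma_t)\cdot h+R_t|h|^2$. Taking $|h|=\delta$ (or $h\to0$ if $\delta=0$) proves (a).

For (b), let $0<\tau\le1$ and $\xi=\tau^{-1/2}(W_{t+\tau}-W_t)$. Condition on the Brownian bridge over $[t,t+\tau]$ and on the increments outside this interval. Then $-\cA_{0,T}(\sigma)$ is affine in $\xi$, with gradient $\Psi(\sigma)=\tau^{-1/2}\int_t^{t+\tau}F(\sigma)\,dr$. So $g(\xi)=-m$ is convex and $C$-Lipschitz, and $\Psi(\gamma)$ is a subgradient. By Lemma~\ref{A1}, with probability at least $1-C\tau$,
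\[
g(\xi+h)\le g(\xi)+\Psi(\gamma)\cdot h+|h|^2/\tau\qquad\text{for all }h\, .
\]
If $\sigma$ has excess $E$, then $g(\xi+h)\ge g(\xi)-E+\Psi(\sigma)\cdot h$. Hence $E\ge\tau|\Psi(\sigma)-\Psi(\gamma)|^2/4$.

Let $\sigma$ realise $Q_t(x)$. On $[t,t+\tau]$ both $\sigma$ and $\gamma$ solve \eqref{ham}. By (a) and Gronwall's lemma, the derivative of $F(\sigma)-F(\gamma)$ is at most $R_t\delta$ there, provided $\tau R_t$ is small. Since $F$ is an embedding, $|F(x)-F(\gamma_t)|\ge c\delta$. So $|\Psi(\sigma)-\Psi(\gamma)|\ge c\sqrt\tau\,\delta$ for all $x$, outside an event $\{R_t>c/\tau\}$ of probability at most $C\tau$. We have shown that $\kappa_t\ge c\tau^2$ with probability at least $1-C\tau$.
\end{proof}

\subsection{Concentration of the minimisers}

\begin{lemma}\label{conc}
There are $c,T_0>0$ such that, for $T\ge T_0$ and each $\varphi$, with probability at least $9/10$ the positions at time $T/2$ of the $\varphi$-minimisers on $[0,T]$ form a set of diameter at most $e^{-cT}$.
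\end{lemma}

\begin{proof}
Let $\sigma$ be a $\varphi$-minimiser, and put $E_t=Q_t(\sigma_t)$. For $s<t$ we have $\psi_t^-(\sigma_t)=\psi^-_s(\sigma_s)+\cA_{s,t}(\sigma)$ and $\psi_s^+(\sigma_s)\le\cA_{s,t}(\sigma)+\psi_t^+(\sigma_t)$. So $E_t$ is nondecreasing. Also,
\begin{gather*}
E_t\le\psi_t^-(\sigma_t)+A_{t,T}(\sigma_t,\gamma_T)-\psi^-_t(\gamma_t)-A_{t,T}(\gamma_t,\gamma_T)\, ,\\
\psi_t^-(\sigma_t)+A_{t,T}(\sigma_t,\sigma_T)\le\psi_t^-(\gamma_t)+A_{t,T}(\gamma_t,\sigma_T)\, ,
\end{gather*}
which together give
\begin{equation}\label{entry}
\kappa_t\dist(\sigma_t,\gamma_t)^2\le E_t\le\Delta_{t,T}\, .
\end{equation}

Let $\eta=1/120$, and use Lemma~\ref{nondeg} to fix $\kappa\in(0,1)$ with $\PP(\kappa_t<\kappa)\le\eta$. Call $t$ \emph{regular} if $\kappa_t\ge\kappa$. Put $L=8/\kappa$. An interval $I=[s-L,s+L]\subset[1,T-1]$ is \emph{good} if the regular times have measure at least $L/2$ in each half of $I$, and if the increments of $W$ in the $2$-neighbourhood of $I$ are bounded by $B$. For a large fixed $B$, Markov's inequality shows that $I$ is good with probability at least $1-5\eta$. We claim that there is $\epsilon_0>0$ such that, for good $I$ and every $\sigma$,
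\begin{equation}\label{halve}
E_{s+L}\le\epsilon_0\quad\Longrightarrow\quad E_{s-L}\le E_{s+L}/2\, .
\end{equation}

Put $\epsilon=E_{s+L}$. At regular times in $I$ we have $\dist(\sigma_t,\gamma_t)^2\le\epsilon/\kappa$. Lift $u=\sigma-\gamma$ to $\R^d$ so that $|u|$ equals this distance at one such time. Lemma~\ref{nondeg}(a) and Gronwall's lemma give $|u|+|\dot u|=O(\sqrt\epsilon)$ on $I$, with constants depending on $\kappa$ and $B$. For small $\epsilon$, therefore, $|u_t|=\dist(\sigma_t,\gamma_t)$ throughout $I$. Choose a Lipschitz function $\chi:I\to[0,1]$ which vanishes at the endpoints and equals $1$ at $s$, with $\dot\chi$ supported on the regular times and $|\dot\chi|$ constant on those of each half. Then $|\dot\chi|\le2/L$ and $\int\dot\chi^2\le4/L$.

Let $\mathfrak q$ be the second differential at $\gamma$ of the action on $I$. Both $\gamma$ and $\gamma+u$ are critical for the variation $\chi^2u$, so $\mathfrak q(u,\chi^2u)=O(\epsilon^{3/2})$. By \eqref{parts}, the integrand of $\mathfrak q(u,v)$ is
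\[
\dot u\cdot\dot v+\nabla^2(w\cdot F)(\dot u,v)+\nabla^2(w\cdot F)(u,\dot v)
\]
plus a bilinear form in $(u,v)$. This gives the classical localisation identity $\mathfrak q(\chi u,\chi u)=\mathfrak q(u,\chi^2u)+\int\dot\chi^2|u|^2$. The curve $\gamma+\chi u$ passes through $\sigma_s$ at time $s$. Hence
\[
E_{s-L}\le E_s\le\tfrac12\mathfrak q(\chi u,\chi u)+O(\epsilon^{3/2})\le\frac{2\epsilon}{\kappa L}+O(\epsilon^{3/2})=\frac\epsilon4+O(\epsilon^{3/2})\, ,
\]
which proves \eqref{halve}.

Place $\lfloor T/8L\rfloor$ consecutive intervals of length $2L$ in $[T/2,3T/4]$. With probability at least $1-10\eta$, at least half of them are good. By \eqref{soft} and \eqref{entry}, for large $T$, with probability at least $1-\eta$ we have $E_{3T/4}\le\epsilon_0$ for all $\sigma$. Then \eqref{halve} and monotonicity give $E_{T/2}\le e^{-cT}$ for all $\sigma$. Finally, $T/2$ is regular with probability at least $1-\eta$, and $12\eta=1/10$.
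\end{proof}

\begin{proof}[Proof of Proposition~\ref{mix}]
Fix $\varphi$, $\varphi'$ and a large time $\ell$. Apply Lemma~\ref{conc} on $[0,\ell]$ to $\varphi$, to $\varphi'$, and, with time reversed, to the zero function. A curve minimising $\varphi(\gamma_0)+\cA_{0,\ell}(\gamma)$ belongs to the first and third families of minimisers. Likewise the second family meets the third. So, with probability at least $7/10$, the three sets of positions have a union of diameter at most $3e^{-c\ell}$. By \eqref{bottleneck}, after decreasing $c$,
\[
\PP\bigl(\osc(K_{0,\ell}\varphi-K_{0,\ell}\varphi')>e^{-c\ell}\bigr)\le1/2\, .
\]
This is uniform in $\varphi,\varphi'$, and the oscillation never increases. By the Markov property, the same probability at time $n\ell$ is at most $2^{-n}$.

Take $\ell=T^{1/3}$. Apply this bound on $[1,T]$ to $\varphi=A_{0,1}(x,\cdot)$ and $\varphi'=A_{0,1}(x',\cdot)$, with $x,x'$ in a net of mesh $e^{-c\ell}$. Since $A_{0,1}$ is $R_0$-Lipschitz, $\Delta_{0,T}\le R_0e^{-c\ell}$ outside an event of probability at most $Ce^{C\ell}2^{-\ell^2}$. As $\Delta_{0,T}\le R_0$ in all cases, the proposition follows.
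\end{proof}

\section{Shifts of the noise which imitate a perturbation}\label{shifts}

Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2([0,T],\R^M)$. Adding $y$ to $\dot W$ lowers the action of $\gamma$ by $\langle y,F(\gamma)\rangle$. Adding $h=(e,U)$ to $\theta$ lowers it by $\int_0^Tg_h(\gamma,\dot\gamma)\,ds$, where
\[
g_h(q,p)=e\cdot p+U(q)\, .
\]
In this section we collect what is needed to match these two quantities along minimisers.

\subsection{Iterated integrals and the space $\cG$}

Let $w$ be a Brownian motion in $\R^M$ on $[0,1]$, and let $w^a$ run over the monomials of degree at most two in its coordinates. For a word $\alpha=(a_1,\dots,a_j)$ of length $|\alpha|=j$, put
\[
I_\alpha(r)=\int_{r>r_1>\dots>r_j>0}w^{a_1}(r_1)\cdots w^{a_j}(r_j)\,dr_1\cdots dr_j\, ,\qquad I_\emptyset=1\, .
\]
The next lemma is a variant of a classical fact (see \cite{KS}).

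\begin{lemma}\label{gram}
For each $n$, the inverse of the Gram matrix $\Gamma=\bigl(\int_0^1I_\alpha I_\beta\bigr)_{|\alpha|,|\beta|<n}$ has moments of all orders.
\end{lemma}

\begin{proof}
We use the following case of the theorem of Hairer and Mattingly on Wiener polynomials \cite[Theorem 7.1]{HM}. There is $c>0$ such that, outside an event which is negligible as $\epsilon\to0$, any functions $Z_a$ on $[0,1]$ (possibly random and not adapted) with Lipschitz norms below $\epsilon^{-c}$ and $\|\sum_aw^aZ_a\|_\infty\le\epsilon$ satisfy $\max_a\|Z_a\|_\infty\le\epsilon^c$.

We show by induction on $n$ that there is $c_n>0$ such that, outside a negligible event, any $Z=\sum_{|\alpha|<n}z_\alpha I_\alpha$ with $|z|\le1$ and $\|Z\|_{L^2}\le\epsilon$ has $|z|\le\epsilon^{c_n}$. This is clear for $n=1$. The $1/3$-H\"older norm of $Z'$ is bounded by a variable having all moments. By interpolation, $\|Z\|_{C^1}$ is at most a positive power of $\epsilon$, outside a negligible event. Now $Z(0)=z_\emptyset$, and $Z'=\sum_aw^aZ_a$ with $Z_a=\sum_{|\beta|<n-1}z_{a\beta}I_\beta$. The Lipschitz norms of the $Z_a$ are also bounded by a variable having all moments. The quoted theorem and the induction hypothesis complete the step.

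So the least eigenvalue of $\Gamma$ exceeds $\epsilon^2$ outside a negligible event.
\end{proof}

We denote by $\|\cdot\|_{j,p}$ the Malliavin--Sobolev norm with $j$ derivatives in $L^p$, see \cite{Nu}.

\begin{proposition}\label{control}
Let $\cG_0$ be a finite-dimensional subspace of $\cG$, with a norm $|\cdot|$, and let $J\ge1$. For $T\ge2$, $s\in[0,T]$ and $\eta\in(0,1)$, there are functionals $y_s(g)$ of $W$, with values in $L^2([0,T],\R^M)$, which are linear in $g\in\cG_0$, independent of $\theta$, supported in a fixed unit interval, and have the following properties.

{\rm(a)} $\|y_s(g)\|_{j,p}\le C_{j,p}|g|/\eta$ for all $j\ge0$ and $1<p<\infty$.

{\rm(b)} If $\gamma$ is a minimiser on $[0,T]$, for some $\theta\in\Theta$ and some continuous path $W'$ with $\sup_{[0,T]}|W'-W|\le\epsilon\le1$, then
\[
\bigl|\langle y_s(g),F(\gamma)\rangle-g(\gamma_s,\dot\gamma_s)\bigr|\le(\eta^J+\epsilon/\eta)\,|g|\,\Xi_s\, .
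\]
Here $\Xi_s$ is a random variable with all moments finite. These moments and the constants $C_{j,p}$ are bounded independently of $s$, $T$ and $\eta$.
\end{proposition}

\begin{proof}
The space $\cG$ is invariant under $p\mapsto-p$, so by time reversal we may assume $s\ge T/2$. Put $w(r)=W_{s-r}-W_s$ for $0\le r\le1$. First let $W'=W$, and let $z(r)=(q,P)(s-r)$ as in Lemma~\ref{basic}, so that $z(0)=(\gamma_s,\dot\gamma_s)$. By \eqref{ham}, every smooth $g$ satisfies $\frac d{dr}g(z)=\sum_aw^a\,X_ag(z)$. The $X_a$ are smooth vector fields, polynomial in $P$. Those attached to the monomials $1$ and $w_i$ are
\[
X_0=-P\cdot\nabla_q+\nabla V\cdot\nabla_P\, ,\qquad X_i=\nabla F_i\cdot\nabla_q-(\nabla^2F_i\,P)\cdot\nabla_P\, .
\]
For $f=f(q)$ we find
\[
X_if=\nabla F_i\cdot\nabla f\, ,\qquad X_0f=-P\cdot\nabla f\, ,\qquad X_iX_0F_l=-P\cdot[\nabla F_i,\nabla F_l]\, .
\]
Write $X_\alpha=X_{a_j}\cdots X_{a_1}$. Each element of $\cG$ is thus a linear combination of functions $X_\alpha F_l$ which do not depend on $\theta$. It suffices to treat one such function $g=X_\alpha F_l$.

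Define $\tau$ by $\tau^{2|\alpha|+1}=\eta$, and let $n=(J+1)(2|\alpha|+1)$. Iterating the integrated equation $n$ times gives, for $0\le r\le\tau$,
\begin{equation}\label{chen}
\Bigl|F_l(\gamma_{s-r})-\sum_{|\beta|<n}I_\beta(r)\,X_\beta F_l(\gamma_s,\dot\gamma_s)\Bigr|\le(\tau^n+\epsilon)R_s\, .
\end{equation}
This also holds when $W'\ne W$, since the iterated integrals of the two paths differ by at most $\epsilon R_s$.

Let $\tilde I_\beta$ and $\tilde\Gamma$ be built from the Brownian motion $\tau^{-1/2}w(\tau\,\cdot)$. Then $I_\beta(\tau r)=\tau^{d_\beta}\tilde I_\beta(r)$, with $0\le d_\beta\le2|\beta|$. Set
\[
y(r)=\tau^{-1-d_\alpha}\sum_{|\beta|<n}(\tilde\Gamma^{-1})_{\alpha\beta}\,\tilde I_\beta(r/\tau)\, ,\qquad0\le r\le\tau\, .
\]
Then $\int_0^\tau yI_\beta=\delta_{\alpha\beta}$ for $|\beta|<n$. Let the $l$-th component of $y_s(g)$ be $y(s-\cdot)$ on $[s-\tau,s]$, and let $y_s(g)$ vanish otherwise. The $\tilde I_\beta$ are polynomial Wiener functionals, so Lemma~\ref{gram} shows that all Malliavin--Sobolev norms of $\tilde\Gamma^{-1}$ are finite. Brownian scaling preserves these norms. Hence $\|y_s(g)\|_{j,p}\le C_{j,p}\tau^{-1/2-d_\alpha}\le C_{j,p}/\eta$, which is (a). For (b), integrate \eqref{chen} against $y$ and use $\tau^n=\eta^{J+1}$. One can take $\Xi_s=\eta\|y_s(g)\|R_s$.
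\end{proof}

Under (B1), the function $g_h$ belongs to $\cG$ when $h=(e,0)$, and nothing more is needed. The rest of this section concerns (B2).

\subsection{Interpolation and clusters of minimisers}

\begin{lemma}\label{interp}
Assume {\rm(B2)}. For $k,N\ge1$ there are constants $C,r$ and a finite-dimensional normed subspace $\cU_0\subset\cU$ with the following property. For every nonempty set $\Sigma\subset\T^d$ of at most $k$ points and every $U\in C^\infty(\T^d)$, there is $f\in\cU_0$ of norm at most $C\|U\|_{C^r}$ with
\[
|f-U|+|\nabla f-\nabla U|\le C\|U\|_{C^r}\dist(\cdot,\Sigma)^N .
\]
\end{lemma}

\begin{proof}
By compactness, it suffices to treat tuples $\mathbf x=(x_1,\dots,x_k)$ near a given one, repetitions being allowed. They lie in a common coordinate cube. On each axis, take as nodes the corresponding coordinates of the $x_i$, each repeated $N+1$ times. Let $D_{\mathbf x}U$ be the vector of tensor products of the Newton divided differences at these nodes. By the Hermite--Genocchi formula, it is continuous in $\mathbf x$ and bounded by $C\|U\|_{C^r}$, for some $r>N$. The components of $D_{\mathbf x}$ are linearly independent distributions with finite support. By (B2), the restriction of $D_{\mathbf x}$ to $\cU$ is onto. So it is onto on some finite-dimensional subspace, with a right inverse which stays bounded for nearby $\mathbf x$. Choose $f$ with $D_{\mathbf x}f=D_{\mathbf x}U$ in this way. All derivatives of $f-U$ of order at most $N$ vanish on $\Sigma$, and Taylor's formula concludes.
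\end{proof}

From now on $\rho>0$ is small, and $T$ is an integer with
\begin{equation}\label{time}
|\log\rho|^4\le T\le2|\log\rho|^4 .
\end{equation}
Fix $\theta_0\in\Theta$ and $x\in\T^d$. Let $\mathcal M_\rho(W)$ be the set of curves on $[0,T]$ which end at $x$ and are $0$-minimisers for some $\theta\in\Theta$ and some continuous $W'$ with $|\theta-\theta_0|\le\rho$ and $\sup_{[0,T]}|W'-W|\le\rho$.

\begin{proposition}\label{cluster}
Assume {\rm(B2)}. For every integer $J\ge1$ there are $k\ge1$ and $a>0$ such that, for each $s\in[0,T]$, the set $\{\gamma_s\mid\gamma\in\mathcal M_\rho(W)\}$ is covered by $k$ balls of radius $\rho^a$, outside an event of probability at most $C\rho^J$. The constants do not depend on $s$, $x$ or $\theta_0$.
\end{proposition}

\begin{proof}
Let $k=2J$, and take $\cU_0$ and $r$ from Lemma~\ref{interp}, for $k+1$ points and $N=1$. Put $\eta=\rho^{1/100}$ and $a=1/(100r)$. Apply Proposition~\ref{control} to $\cU_0$, with this $\eta$ and with exponent $3$. Outside a negligible event, we have $\Xi_s\le\eta^{-1/2}$, the operator $y_s$ has norm at most $\eta^{-3/2}$, and $|W|\le T$ on $[-2,T+2]$. Assume this. All curves in $\mathcal M_\rho(W)$ then have velocity at most $T^C$. By \eqref{parts}, their action for $(\theta_0,W)$ exceeds $S_T(x)$ by at most $\rho T^C\le\eta^{90}$.

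Suppose that the covering fails. Then there are $\gamma^0,\dots,\gamma^k\in\mathcal M_\rho(W)$ whose positions at time $s$ are $\rho^a$-separated. Lemma~\ref{interp}, applied to bump functions, gives $f_1,\dots,f_k\in\cU_0$ of norm at most $C/\eta$ with $f_i(\gamma^j_s)=\delta_{ij}$. The functions $y_i=y_s(f_i)$ satisfy
\[
\|y_i\|\le\eta^{-3}\, ,\qquad\langle y_i,F(\gamma^j)\rangle=\delta_{ij}+O(\eta)\, .
\]
Divide the unit interval carrying the $y_i$ into $\lceil\eta^{-5}\rceil$ equal parts. The corresponding $\R^M$-valued step functions have an orthonormal basis $\phi_1,\dots,\phi_D$, with $D\le C\eta^{-5}$. Let $v_j=(\langle\phi_l,F(\gamma^j)\rangle)_l\in\R^D$. On this interval, $F(\gamma^j)$ is within $\eta^5T^C\le\eta^4$ of its projection on step functions. So the coordinate vectors $\hat y_i$ of the projections of the $y_i$ satisfy $\hat y_i\cdot(v_j-v_0)=\delta_{ij}+O(\eta)$. It follows that the $D\times k$ matrix with columns $v_j-v_0$ has least singular value at least $c\eta^3$.

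Choose a set $E$ of $k$ rows whose minor has maximal modulus. By Cramer's rule, every row is a combination of these with coefficients in $[-1,1]$. So the square submatrix has least singular value at least $c\eta^3D^{-1/2}$. The projections $v_j^E\in\R^E$ therefore span a simplex which contains a ball of radius $\eta^6$.

Now fix $E$. Let $\xi=(\int\phi_l\cdot dW)_{l\in E}$, and condition on the part of the noise orthogonal to $\xi$. For the parameter $\theta_0$, the function $g(\xi)=-S_T(x)$ is convex and $C$-Lipschitz. In the situation above,
\[
g(\xi+h)\ge g(\xi)+v_j^E\cdot h-\eta^{90}\qquad\text{for all $h$ and $j$},
\]
and the same holds for every point of the simplex. By Lemma~\ref{A2} this has probability at most $C(\eta^{90}/\eta^{12})^k$. Summing over the at most $D^k$ sets $E$ gives $C\eta^{73k}\le C\rho^J$.
\end{proof}

\section{Proof of the main theorem}\label{proofmain}

An \emph{observable} is a function $\Phi:C(\T^d)\to\R$ such that
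\[
|\Phi(\varphi)-\Phi(\varphi')|\le C\bigl(1+\|\varphi\|_\infty+\|\varphi'\|_\infty\bigr)^C\|\varphi-\varphi'\|_\infty\, .
\]
No differentiability is assumed. Polynomials in the Fourier coefficients of $\nabla\varphi$ are examples. We call $\Phi$ an \emph{$n$-point observable} if it depends only on the values of $\varphi$ at $n$ given points. The sup norms above may then be taken over these points.

\begin{theorem}\label{main}
Let $F:\T^d\to\R^M$ be a $C^\infty$ embedding.

{\rm(a)} Assume {\rm(B1)}. For every $V\in C^\infty(\T^d)$ and every observable $\Phi$, the functions $b\mapsto\Hb(b,V)$ and $b\mapsto\E\,\Phi(\psi_0^{b,V})$ are $C^\infty$ on $\R^d$.

{\rm(b)} Assume {\rm(B2)}. For every $n$ and every $n$-point observable $\Phi$, the functions $\theta\mapsto\Hb(\theta)$ and $\theta\mapsto\E\,\Phi(\psi_0^\theta)$ are $C^\infty$ on each finite-dimensional affine subspace of $\R^d\times C^\infty(\T^d)$.
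\end{theorem}

\begin{proof}
In case (a), we take $\Theta\subset\R^d\times\{V\}$. Fix an integer $J\ge1$. Let $\rho$ be small, let $T$ satisfy \eqref{time}, and let $\theta_0$ be such that the ball of radius $\rho$ around it lies in $\Theta$. Constants may depend on $J$ and $\Phi$, but not on $\rho$, $T$ or $\theta_0$. Put $Z(\theta)=\Phi(S_T^\theta)$. In the first two steps we find a polynomial $\mathcal P$ of degree less than $J$ such that
\begin{equation}\label{taylor}
|\E\,Z(\theta_0+h)-\mathcal P(h)|\le C\rho^J\qquad\text{for }|h|\le\rho^5 .
\end{equation}

\smallskip
{\bf Step 1: A shift of the noise for each direction $h$.}

Let $\nu=\rho^2$, and write $W=\sqrt{1-\nu^2}\,W^{(0)}+\nu W^{(1)}$ with independent Brownian motions $W^{(0)}$, $W^{(1)}$. We shall locate the minimisers using $W^{(0)}$ and integrate by parts in $W^{(1)}$. Malliavin derivatives now refer to $W^{(1)}$, and expectations to both motions. Since $\nu\le1$, Proposition~\ref{control}(a) remains valid.

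Call a curve \emph{relevant} if it is a $0$-minimiser on $[0,T]$ for $W$ and some $\theta$ with $|\theta-\theta_0|\le\rho$, and if, in case (b), it ends at one of the $n$ points of $\Phi$. We construct a random $Y_h\in L^2([0,T],\R^M)$, linear in $h$, and a random variable $\cE$, such that
\begin{equation}\label{size}
\|Y_h\|_{j,p}\le C_{j,p}T|h|/\rho\, ,\qquad\|\cE\|_{L^2}\le CT\rho^J ,
\end{equation}
and such that every relevant curve $\gamma$ satisfies
\begin{equation}\label{match}
|\ell_h(\gamma)|\le|h|\,\cE\, ,\qquad\text{where }\ \ell_h(\gamma)=\langle Y_h,F(\gamma)\rangle-\int_0^Tg_h(\gamma,\dot\gamma)\,ds\, .
\end{equation}

In case (a), we have $g_h\in\cG$. Apply Proposition~\ref{control} with $\eta=\rho$ and $\epsilon=0$, and put $Y_h=\int_0^Ty_s(g_h)\,ds$ and $\cE=C\rho^J\int_0^T\Xi_s\,ds$.

In case (b), we have $\sup_{[0,T]}|W-W^{(0)}|\le\rho$ outside a negligible event. Apply Proposition~\ref{cluster} to $W^{(0)}$, with exponent $4J$, for each of the $n$ endpoints. For every $s$ we obtain a nonempty set $\Sigma_s$ of at most $nk$ points, depending only on $W^{(0)}$, and an event $B_s$ of probability at most $C\rho^{4J}$, such that outside $B_s$ all relevant curves have $\dist(\gamma_s,\Sigma_s)\le2\rho^a$. We take $\Sigma_s$ in a fixed finite $\rho^a$-net, so that it can be chosen measurably.

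On each coordinate circle, the projection of $\Sigma_s$ misses an open arc of length $2\pi/nk$. So for $e\in\R^d$ there is a function on $\T^d$, with $C^r$ norm at most $C_r|e|$ for each $r$, whose gradient equals $e$ within distance $1/nk$ of $\Sigma_s$. Let $h=(e,U)$ run over a basis of directions. Apply Lemma~\ref{interp}, with $N\ge J/a$, to this function and to $U$, and extend linearly in $h$. We get functions $g_{h,s}$ in a fixed finite-dimensional subspace $\cG_0\subset\cG$, which depend only on $W^{(0)}$, have norm at most $C|h|$, and satisfy
\[
|g_{h,s}(q,p)-g_h(q,p)|\le C|h|(1+|p|)\dist(q,\Sigma_s)^N .
\]
Put $Y_h=\int_0^Ty_s(g_{h,s})\,ds$, again with $\eta=\rho$. The coefficients of $g_{h,s}$ have zero Malliavin derivative. So \eqref{size} and \eqref{match} hold with
\[
\cE=C\int_0^T\bigl(\rho^J\Xi_s+(\rho^J+\mathbf 1_{B_s})R_s\bigr)ds\, .
\]

\smallskip
{\bf Step 2: Repeated integration by parts.}

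Fix $|h|\le\rho^5$, and write $Z_t=Z(\theta_0+th)$ for $t\in[0,1]$. Given $W^{(0)}$, this is a locally Lipschitz function of $(t,W^{(1)})$, with Lipschitz constants of polynomial growth in the sup norm of $W^{(1)}$. Such a function is G\^ateaux differentiable almost everywhere, for the product of Lebesgue and Wiener measures. It has one Malliavin derivative $\mathrm D$ in every $L^p$, which is given by the G\^ateaux derivative (\cite{Ph}, \cite[\S5.11]{Bog}).

Consider a point of differentiability, and freeze the value of $Y_h$ there. Add $\epsilon h$ to the parameter and $-\epsilon Y_h$ to $\dot W$. The action of every curve changes by exactly $\epsilon\ell_h$. So the change in $S_T(x)$ lies between $\epsilon\ell_h(\gamma^\epsilon)$ and $\epsilon\ell_h(\gamma^0)$, where $\gamma^\epsilon$ and $\gamma^0$ are $0$-minimisers ending at $x$ for the new and the old action. As $\epsilon\to0$, all limit points of the curves $\gamma^\epsilon$ are relevant, even if $x$ varies among the allowed endpoints. Also $\ell_h$ is continuous for uniform convergence, because $\int e\cdot\dot\gamma$ depends only on the endpoints of a lift. Thus \eqref{match} gives
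\[
\bigl|\partial_tZ_t-\nu^{-1}\langle\mathrm DZ_t,Y_h\rangle\bigr|\le C\bigl(1+\|S_T\|_\infty\bigr)^C|h|\,\cE\, .
\]
Since $\|S_T\|_\infty\le\sum_{j<T}R_j$, the factor in front of $|h|\cE$ has $L^4$ norm at most $T^C$, and so has $Z_t$.

Let $\mathrm D^*$ be the adjoint of $\mathrm D$, and define
\[
m_0=1\, ,\qquad m_{j+1}=\nu^{-1}\mathrm D^*(m_jY_h)\, .
\]
The variable $m_j$ does not depend on $t$, and it is a homogeneous polynomial of degree $j$ in $h$. We use Meyer's inequality $\|\mathrm D^*Y\|_{i,p}\le C_{i,p}\|Y\|_{i+1,p}$ and H\"older's inequality for these norms \cite[\S1.5]{Nu}. Their constants do not depend on $T$. With \eqref{size} they give
\[
\|m_j\|_{L^4}\le C\bigl(T|h|/\nu\rho\bigr)^j\le C(T\rho^2)^j\, ,\qquad j\le J\, .
\]
Integrating by parts, we obtain for $j<J$ and almost every $t$
\[
\Bigl|\frac d{dt}\E[Z_tm_j]-\E[Z_tm_{j+1}]\Bigr|\le T^C|h|\rho^J\le C\rho^J .
\]
Moreover $|\E[Z_tm_J]|\le T^C\rho^{2J}\le C\rho^J$. Integrating these relations successively in $t$ gives \eqref{taylor}, with $\mathcal P(h)=\sum_{j<J}\E[Z_0m_j]/j!$.

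\smallskip
{\bf Step 3: From polynomial approximation to smoothness.}

Let $G(\theta)$ be either $\Hb(\theta)$ or $\E\,\Phi(\psi_0^\theta)$, and take $T=\lceil|\log\rho|^4\rceil$. In the first case, apply \eqref{taylor} to the observable $\varphi\mapsto\varphi(0)$, at times $T$ and $T+1$. In the second case, apply it to $\varphi\mapsto\Phi(\varphi-\varphi(0))$, and note that $\psi_T$ and $S_T-S_T(0)$ are bounded by $R_T$. By \eqref{finite} and Proposition~\ref{mix}, these finite-time expectations approximate $G$, uniformly on $\Theta$, to within $Ce^{-cT^{1/3}}\le C\rho^J$. So $G$ is continuous, and on every small ball of radius $r=\rho^5$ it is within $Cr^{J/5}$ of a polynomial of degree less than $J$. This is locally uniform in the interior of $\Theta$.

Let $\zeta$ be a smooth function supported in the unit ball, with integral $1$ and vanishing moments of orders $1,\dots,J-1$. Let $\zeta_r$ be its rescaling to radius $r$, with the same integral. All derivatives of $\zeta_r-\zeta_{r/2}$ annihilate polynomials of degree less than $J$. So the derivatives of order $j$ of $G*(\zeta_r-\zeta_{r/2})$ are $O(r^{J/5-j})$. Summing over dyadic $r$ shows that $G$ is $C^j$ for $j<J/5$. Since $J$ and $\Theta$ are arbitrary, the theorem is proved.
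\end{proof}

\section{Positivity of the curvature}\label{curvature}

In this section $V$ is fixed, $\Theta$ is a ball of values of $b$, and no bracket condition is assumed unless stated.

\begin{theorem}\label{curv}
Let $F$ be a $C^\infty$ embedding and $V\in C^\infty(\T^d)$. For every ball in $\R^d$ there is $c>0$ such that $b\mapsto\Hb(b)-c|b|^2$ is convex on this ball.
\end{theorem}

\begin{corollary}\label{diffeo}
If in addition {\rm(B1)} or {\rm(B2)} holds, then $\nabla\Hb$ is a $C^\infty$ diffeomorphism of $\R^d$. The Legendre transform of $\Hb$, that is, Mather's $\beta$-function, is $C^\infty$ with positive definite Hessian.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{diffeo}]
Testing the action on a line of velocity $b$ gives $\Hb(b)\ge|b|^2/2+\min V$. By Theorems~\ref{main} and~\ref{curv}, the function $\Hb$ is also smooth, with positive definite Hessian. These properties imply both claims.
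\end{proof}

The proof of the theorem rests on two lemmas. The first says that the past reacts to $b$ in a bounded way. The second says that the noise can make all minimisers wind as much as we like.

\begin{lemma}\label{lip}
There is $C_1$ such that $\E\,\osc(S_T^b-S_T^{b'})\le C_1|b-b'|$ for all $T\ge2$ and $b,b'\in\Theta$.
\end{lemma}

\begin{proof}
Let $D(b)$ be the supremum of $|\int_0^T(\dot\sigma-\dot\sigma')|$ over pairs of $0$-minimisers. For a unit vector $e$, the concave function $s\mapsto S_T^{b+se}(x)$ has derivative $-e\cdot\int\dot\sigma$ almost everywhere, where $\sigma$ is any $0$-minimiser ending at $x$. So the oscillation in the lemma is at most the integral of $D$ over the segment $[b,b']$. It remains to bound $\E\,D(b)$.

Let $\chi$ be a smooth function on the circle, with mean value $1$, vanishing on $[-1,1]$. For any curve $u$ in the circle, $\int\dot u=\int\chi(u)\dot u+O(1)$. Apply this to the coordinates of $\sigma-\sigma'$. By \eqref{entry}, we have $\dist(\sigma_t,\sigma'_t)\le1$ whenever $\kappa_t>4\Delta_{t,T}$. Hence
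\[
D(b)\le R_0+R_T+\int_1^{T-1}R_t\,\mathbf 1\{\kappa_t\le4\Delta_{t,T}\}\,dt\, .
\]
By Lemma~\ref{nondeg}(b) and Proposition~\ref{mix}, the event in the integral has probability at most $Ce^{-c(T-t)^{1/3}}$. The Cauchy--Schwarz inequality concludes.
\end{proof}

\begin{lemma}\label{drag}
Let $e$ be a unit vector and $\Lambda>0$. With positive probability, every minimiser $\gamma$ on $[0,2]$, for every $b\in\Theta$, satisfies $e\cdot\int_0^2\dot\gamma\ge\Lambda$.
\end{lemma}

\begin{proof}
Let $\epsilon,t_0\in(0,1)$. On $[1,2]$, put
\[
y(t)=x_0+\epsilon e\log\frac{t-1+t_0}{t_0}\, .
\]
Since $F$ is an immersion, there is a smooth path $W^*$ with $\nabla(\dot W^*\cdot F)(y)=-\ddot y$ and $|\dot W^*_t|\le C\epsilon(t-1)^{-2}$. For this noise, and for $u:[1,2]\to\R^d$ with $u(1)=0$, an integration by parts gives
\begin{align*}
\cA_{1,2}(y+u)-\cA_{1,2}(y)=\frac12\int|\dot u|^2&-\int\dot W^*\cdot\bigl(F(y+u)-F(y)-DF(y)u\bigr)\\
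&+O(1+|u(2)|)\, ,
\end{align*}
uniformly in $t_0$. Hardy's inequality says that $\int|u|^2(t-1)^{-2}\le4\int|\dot u|^2$. So we can fix $\epsilon$, independently of $t_0$, such that the second integral has modulus at most $\frac14\int|\dot u|^2$. Every endpoint in $\T^d$ is reached with a linear $u$ of bounded slope. Therefore a minimiser $\gamma=y+u$ starting at $x_0$ has $\frac14|u(2)|^2\le C(1+|u(2)|)$. It follows that $e\cdot\int_1^2\dot\gamma\ge\epsilon\log(1/t_0)-C$.

Fix $t_0$ so that this exceeds $\Lambda+C_0+1$, with $C_0$ from Lemma~\ref{pin}. By compactness of minimisers, there is $\epsilon'>0$ such that $e\cdot\int_1^2\dot\gamma\ge\Lambda+C_0$ whenever $\gamma_1$ is within $\epsilon'$ of $x_0$ and the increments of $W$ on $[1,2]$ are within $\epsilon'$ of those of $W^*$. The last condition has positive probability, and it implies that $A_{1,2}$ is $B$-Lipschitz for some fixed $B$. Intersect it with the independent event given by Lemma~\ref{pin} for $B$ and $\epsilon'$.
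\end{proof}

\begin{proof}[Proof of Theorem~\ref{curv}]
Fix a unit vector $e$, and let $b=b_0+se$ run over a chord of $\Theta$. Take $T=2N$, and divide $[0,T]$ into the blocks $I_n=[2n,2n+2]$. The variable $X=-\min_{x,y}A_{0,T}(x,y)$ is a jointly convex function of $s$ and $W$, and $\E X/T\to\Hb(b)$. We shall bound its second derivative in $s$ from below by means of a mixed derivative.

\smallskip
{\bf Step 1: A mixed derivative of order $N$.}

Let $\omega_-$ and $\omega_+$ be the infimum and the supremum of $e\cdot\int_0^2\dot\gamma$ over all minimisers on $[0,2]$ and all $b\in\Theta$. Both are bounded in modulus by $R_1$. Let $f$ be a square integrable function of the noise in $I_0$, with mean zero, and let $f_n$ be the same function of the noise in $I_n$. Write
\[
X=-\min_{x,y}\bigl(\psi^-(x)+A_{2n,2n+2}(x,y)+\psi^+(y)\bigr)\, ,
\]
where $\psi^-=S_{2n}$ and $\psi^+=\min_zA_{2n+2,T}(\cdot,z)$. (For the first or last block, one of these is zero.) They are independent of $f_n$, so we may subtract $\psi^\pm(0)$ from them without changing $\E[Xf_n]$. Increase $s$ by $\delta>0$. By Lemma~\ref{lip} and time reversal, each normalised $\psi^\pm$ changes, in sup norm, by an amount which is independent of $f_n$ and has mean at most $C_1\delta$. The change in $-A_{2n,2n+2}$ lies between $\delta\omega_-$ and $\delta\omega_+$, evaluated on $I_n$. Therefore
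\begin{equation}\label{mixed}
\partial_s\E[Xf_n]\ge\mathcal J_e(f):=\E\bigl[f^+\omega_--f^-\omega_+-2C_1|f|\bigr]\, ,
\end{equation}
where $f^\pm$ are the positive and negative parts of $f$.

By Lemma~\ref{drag}, the disjoint events $\{\omega_-\ge2C_1+1\}$ and $\{\omega_+\le-2C_1-1\}$ have positive probability. The difference of their normalised indicators has $\mathcal J_e\ge2$.

Let $\xi\in\R^D$ be the first $D$ coordinates of the white noise on $I_0$ in an orthonormal basis, and let $\varpi$ denote the standard Gaussian density. The functions
\[
f=-\varpi^{-1}\operatorname{div}(\varpi Y)(\xi)\, ,\qquad Y\in C_c^\infty(\R^D,\R^D)\, ,\quad D\ge1\, ,
\]
are dense among square integrable functions of mean zero. Indeed, for fixed $D$, a function of $\xi$ which is orthogonal to all of them has zero gradient. Since $\mathcal J_e$ is continuous on $L^2$, we can fix $f$ of this form with $\mathcal J_e(f)>1$. This inequality persists for nearby $e$, so finitely many choices of $f$ serve for all directions.

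\smallskip
{\bf Step 2: The second derivative in the noise is $O(N)$.}

Let $g=\varpi^{-1}\sum_{i,j}\partial_i\partial_j(\varpi Y^iY^j)(\xi)$, and define $g_n$ like $f_n$. The functions $f$ and $g$ are bounded and have mean zero. Let $X'$ be obtained from $X$ by resampling the increments in $I_n$. Then $\E|X-X'|\le C$, and, for $m>n$,
\[
\E[Xg_n]=\E[(X-X')g_n]\, ,\qquad\E[Xf_nf_m]=\E[(X-X')f_nf_m]\, .
\]
So both quantities are bounded. Suppose that $m\ge n+2$. At time $2m$ the two solutions differ by a constant, up to an error $\Delta_{2n+2,2m}$. Up to the same error, $X-X'$ is thus determined by the two noises before time $2m$. These are independent of $f_m$, so $|\E[Xf_nf_m]|\le C\,\E\,\Delta_{2n+2,2m}$. Proposition~\ref{mix} now gives
\begin{equation}\label{second}
\sum_{n\ne m}\E[Xf_nf_m]+\sum_n\E[Xg_n]\le C_2N\, ,
\end{equation}
with $C_2>0$ independent of $N$, $b$ and $e$.

\smallskip
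{\bf Step 3: Joint convexity.}

Let $\xi_n$ be the copy of $\xi$ in $I_n$, and condition on the part of the noise orthogonal to all the $\xi_n$. The Hessian of $X$ in $(s,\xi_0,\dots,\xi_{N-1})$ is a nonnegative matrix of measures. Evaluate it on the vector field
\[
\bigl(1,-aY(\xi_0),\dots,-aY(\xi_{N-1})\bigr)\, ,\qquad a>0\, .
\]
Taking expectations and integrating by parts against the Gaussian density, we get, as distributions in $s$,
\[
\partial_s^2\,\E X-2a\sum_n\partial_s\E[Xf_n]+a^2\Bigl(\sum_{n\ne m}\E[Xf_nf_m]+\sum_n\E[Xg_n]\Bigr)\ge0\, .
\]
With $a=1/C_2$, the bounds \eqref{mixed} and \eqref{second} give $\partial_s^2\,\E X\ge N/C_2$. Divide by $T=2N$ and let $N\to\infty$. We conclude that $\Hb(b)-|b|^2/(4C_2)$ is convex along every chord of $\Theta$.
\end{proof}

\appendix
\section{Two lemmas on convex functions}

Both lemmas are quantitative forms of classical facts on the singularities of convex functions (see \cite{AAC}, and \cite{KZ} for a relative of the first one). Let $g:\R^k\to\R$ be convex and $L$-Lipschitz, and let $\xi$ be a standard Gaussian vector. Constants depend only on $k$.

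\begin{lemma}\label{A1}
With probability at least $1-CL/\lambda$, we have
\[
g(\xi+h)\le g(\xi)+p\cdot h+\lambda|h|^2
\]
for all $h$ and all subgradients $p$ of $g$ at $\xi$.
\end{lemma}

\begin{proof}
We may assume $\lambda\ge2L$, which settles the case $|h|\ge1$. The Laplacian of $g$ is a positive measure $\mu$, with mass at most $CL$ in each unit ball. Let $\mu^*(\xi)=\sup_{r\le2}r^{-k}\mu(B(\xi,r))$. Apply the Hardy--Littlewood inequality in each unit cube and sum with Gaussian weights. This gives $\PP(\mu^*(\xi)>\lambda)\le CL/\lambda$ for all $\lambda>0$.

The function $G(h)=g(\xi+h)-g(\xi)-p\cdot h$ is nonnegative and subharmonic. Its mean over the sphere of radius $r\le2$ is $C\int_0^rs^{1-k}\mu(B(\xi,s))\,ds\le C\mu^*(\xi)r^2$. Bounding the Poisson kernel, we get $G\le C\mu^*(\xi)r^2$ on the ball of radius $r/2$. Hence $G(h)\le C\mu^*(\xi)|h|^2$ for $|h|\le1$.
\end{proof}

\begin{lemma}\label{A2}
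Let $\Omega$ be the set of $z\in\R^k$ for which there is a ball of radius $r$ all of whose points $p$ satisfy $g(z+h)\ge g(z)+p\cdot h-\epsilon$ for all $h$. Then $\PP(\xi\in\Omega)\le C(L\epsilon/r^2)^k$.
\end{lemma}

\begin{proof}
Let $z\in\Omega$, and let $p$ lie in the concentric ball of radius $r/2$. Then $g(z+h)-g(z)-p\cdot h\ge r|h|/2-\epsilon$. So $x\mapsto g(x)-p\cdot x$ attains its minimum, and it does so only within distance $2\epsilon/r$ of $z$. The slopes $p$ for which a minimum exists satisfy $|p|\le L$. For almost all of them the minimum point $x(p)$ is unique, because the Legendre transform of $g$ is differentiable almost everywhere in its domain. Hence
\[
cr^k\,\mathbf 1_\Omega(\xi)\le\operatorname{Leb}\{p\mid|x(p)-\xi|\le2\epsilon/r\}\, .
\]
The expectation of the right-hand side is at most $CL^k(\epsilon/r)^k$.
\end{proof}

\end{document}
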